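\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Localization length of interacting particles by barrier averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two interacting particles in a weak Cauchy potential on $\Z$ have localization length at most $C \xi^2 \log \xi$ at most energies, where $\xi$ is the one-particle localization length. Up to the logarithm, this is the upper bound predicted by Shepelyansky and Imry. The same argument gives a bound polynomial in $\xi$ at every energy and for any fixed number of particles.
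\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and earlier work}

A single particle in a weak random potential on $\Z$ is localized on some large scale $\xi$. Two particles with a short-range interaction can travel together much farther. Following work of Dorokhov \cite{Do} on bound pairs, Shepelyansky \cite{Sh} and Imry \cite{Im} predicted that the pair is localized on a scale of order $\xi^2$. Von Oppen, Wettig, and M\"uller \cite{OWM} measured this scale by the decay of the two-particle resolvent along the diagonal, and we use the same definition. Numerical work has not led to agreement on the exponent. See Krimer, Khomeriki, and Flach \cite{KKF} and Frahm \cite{Fr}.

Rigorous localization for finitely many interacting particles is due to Chulaevsky and Suhov \cite{CS} and Aizenman and Warzel \cite{AW}, with refinements by Klein and Nguyen \cite{KN}. These theorems require strong disorder, or an interaction that is small in terms of the disorder. The prediction concerns the opposite regime, where the interaction is fixed and the disorder tends to zero. We know of no published bound on the localization length of the interacting Anderson Hamiltonian in that regime. In this article we prove the predicted upper bound, up to a logarithm and at most energies, for the Lloyd model \cite{Ll}, whose potential has the Cauchy law.

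Our proof combines the fractional moments of Aizenman and Molchanov \cite{AM} with the use of rare large potentials as barriers. The latter goes back to Simon and Spencer \cite{SS} and Kirsch, Molchanov, and Pastur \cite{KMP}. Jiang and Shi \cite{JS} recently combined barriers with fractional moments to treat one particle with power-law hopping. The induction on the number of particles follows \cite{CS,AW}.

\subsection{Main results}

Fix $0 < \gamma \leq 1/2$ and let $(V_t)_{t \in \Z}$ be independent with density
\begin{equation*}
v \mapsto \frac{\gamma}{\pi (\gamma^2 + v^2)}.
\end{equation*}
For one particle at an energy $|E| < 2$, the Lyapunov exponent is asymptotic to $\gamma / \sqrt{4 - E^2}$ as $\gamma \to 0$. See Thouless \cite{Th}. Thus $\xi$ is of order $\gamma^{-1}$.

Fix a number of particles $N \geq 1$, a range $r \geq 0$, and an even function $u : \Z \to \R$ that vanishes outside $[-r,r]$. For finite $\Lambda \subset \Z^N$, define $H_\Lambda$ on $\ell^2(\Lambda)$ by
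\begin{equation*}
(H_\Lambda \psi)(x) = \sum_{\substack{y \in \Lambda \\ |y - x|_1 = 1}} \psi(y) + \Big( \sum_i V_{x_i} + \sum_{i < j} u(x_i - x_j) \Big) \psi(x),
\end{equation*}
and let $G_\Lambda = G_\Lambda(E) = (H_\Lambda - E)^{-1}$ for $E \in \R$. For a finite interval $J \subset \Z$, we abbreviate $H_J = H_{J^N}$ and $G_J = G_{J^N}$. The positions of the extreme particles of $x \in \Z^N$ are $\min x$ and $\max x$, and $\diam x = \max x - \min x$. We measure distance by
\begin{equation*}
D(x,y) = \max \{ |\max x - \max y|, |\min x - \min y| \}.
\end{equation*}
In particular, $D((0,0),(n,n)) = |n|$. The letters $C$ and $c$ stand for large and small positive constants, which depend only on $N$ and $r$ and may change from line to line. They do not depend on the strength of the interaction.

We say that \emph{$E$ is localized at length $\ell$} if
\begin{equation}
\label{e.localized}
\E |G_J(x,y;E)|^{1/4} \leq \gamma^{-C} e^{- D(x,y) / \ell}
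\end{equation}
for all finite intervals $J \subset \Z$ and all $x, y \in J^N$.

\begin{theorem}
\label{t.two}
Let $N = 2$ and $1 \leq K \leq \gamma^{-1}$. Every $E \in \R$ outside a deterministic set of Lebesgue measure at most $1/K$ is localized at length
\begin{equation*}
\ell = C K \gamma^{-2} \log (1/\gamma).
\end{equation*}
When $K = \gamma^{-1}$, the exceptional set can be taken to be empty.
\end{theorem}

\begin{theorem}
\label{t.many}
For every $N \geq 1$, every $E \in \R$ is localized at length $\ell = \gamma^{-C}$.
\end{theorem}

Since $D$ is invariant under relabeling the particles, both theorems apply to bosons and fermions. They also control eigenfunctions. Let $(\psi_k)$ be an orthonormal eigenbasis of $H_J$, with eigenvalues $(E_k)$.

\begin{corollary}
\label{c.dynamics}
Let $\ell$ be as in either theorem, and let $B \subset \R$ be a Borel set of energies localized at length $\ell$. Then
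\begin{equation*}
\E \sum_{k : E_k \in B} |\psi_k(x) \psi_k(y)| \leq \gamma^{-C} |B|^{1/2} (1 + \diam x + \diam y)^N e^{- D(x,y) / 8 \ell}
\end{equation*}
for all finite intervals $J$ and all $x, y \in J^N$.
\end{corollary}

The sum on the left dominates $\sup_t |\langle \delta_y, e^{-itH_J} 1_B(H_J) \delta_x \rangle|$, so this is dynamical localization, uniformly in the volume.

\subsection{Barrier averaging}

To move from the left of a site $b$ to its right, the particles must pass through the configurations in which $b$ is occupied. This set is large, but one scalar $V_b$ shifts the energy of all of it. We condition on the rest of the potential and average over $V_b$. If the conditional density of $V_b$ is at most $\kappa$, then the resolvent across $b$ is bounded by $\kappa$ times a product of two independent resolvents, one for each side. No factor for the number of configurations appears. See Lemma \ref{l.cut}.

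Call $b$ a \emph{barrier} if $M \leq V_b \leq 2M$. Given that $b$ is a barrier, we have $\kappa \leq C/M$, and barriers occur at spacing of order $M/\gamma$. Two particles cannot separate by much more than $w = C \gamma^{-1} \log(1/\gamma)$. It follows that about $w$ configurations at each end of the segment between two barriers are relevant. At most energies, the resolvent between the two ends has Frobenius norm of order at most $w$. Each barrier and segment therefore contribute a factor of order $w/M$. Taking $M = C w$ gives decay on the scale $w/\gamma$.

\subsection{Scope and sharpness}

We prove only upper bounds, and we do not identify the exceptional set in Theorem \ref{t.two}. It could contain the band center, where we obtain the exponent $3$. We also rely on the heavy tail of the Cauchy law. For bounded or Gaussian potentials our argument gives no polynomial bound.

For the Cauchy law, the exponent $2$ may not be optimal. Our estimate gains one factor of $1/M$ at a barrier, although both particles have to tunnel through it. Heuristically, the conductance of a barrier is of order $\xi / M^2$, so barriers of height $\xi^{1/2}$ should suffice. We have not proved this.

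\begin{conjecture}
For every $\ep > 0$, Theorem \ref{t.two} holds with $\ell = C_{\ep,K} \gamma^{-3/2-\ep}$.
\end{conjecture}

\section{Averaged resolvent bounds}

For fixed $E$, the resolvent $G_\Lambda$ exists almost surely. Indeed, $\det(H_\Lambda - E)$ is a polynomial in the potential, and it is not the zero polynomial because adding $a$ to every $V_t$ adds $N a$ to $H_\Lambda$. We write $\| \cdot \|_F$ for the Frobenius norm and $G_\Lambda(A,A')$ for the submatrix with rows $A$ and columns $A'$. We write $\E_b$ for expectation over $V_b$ alone, and $n_b(x)$ for the number of particles of $x$ at the site $b$.

The estimates in our first lemma are essentially known. The first is a form of the weak $L^1$ bound of Aizenman, Elgart, Naboko, Schenker, and Stolz \cite{AENSS}. The others come from Lloyd's observation \cite{Ll} that a Cauchy average is an evaluation at a complex point. We include proofs in order to track the dependence on $\gamma$.

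\begin{lemma}
\label{l.basic}
Let $\theta \in \{ 1/4, 1/2, 3/4 \}$, and let $X$ and $Y$ be deterministic real matrices of compatible sizes. If $S$ is a deterministic real symmetric matrix and the real random variable $v$ has density at most $\kappa$, then
\begin{equation}
\label{e.scalar}
\E \| X^T (v + S)^{-1} Y \|_F^\theta \leq C (\kappa \| X \|_F \| Y \|_F)^\theta.
\end{equation}
For all finite $\Lambda \subset \Z^N$ and all $E \in \R$,
\begin{equation}
\label{e.apriori}
\E \| X^T G_\Lambda Y \|_F^\theta \leq C (\gamma^{-1} \| X \|_F \| Y \|_F)^\theta.
\end{equation}
If $N = 1$ and $n \geq 2/\gamma$, then
\begin{equation}
\label{e.ends}
\E |G_{[1,n]}(1,n)|^\theta \leq C.
\end{equation}
If $x \in \Lambda$, $n_b(x) \geq 1$, and the Borel function $h \geq 0$ does not depend on $V_b$, then
\begin{equation}
\label{e.spectral}
\E_b \langle \delta_x, h(H_\Lambda) \delta_x \rangle \leq (\pi \gamma)^{-1} \int_\R h(E) \,dE.
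\end{equation}
\end{lemma}

\begin{proof}
We first reduce \eqref{e.scalar} and \eqref{e.apriori} to quadratic forms. Suppose a random real symmetric matrix $Q$ satisfies $\E |\langle \phi, Q \phi \rangle|^\theta \leq C \kappa^\theta$ for all real unit vectors $\phi$. Polarization and scaling give
\begin{equation*}
\E |\langle \phi, Q \psi \rangle|^\theta \leq C (\kappa \| \phi \| \| \psi \|)^\theta
\end{equation*}
for all real $\phi$ and $\psi$. Let $g$ and $g'$ be independent standard Gaussian vectors. For a fixed real matrix $Z$, we have $\E \| Z g' \|^2 = \| Z \|_F^2$ and $\E \| Z g' \|^4 \leq 3 \| Z \|_F^4$. H\"older's inequality then gives
\begin{equation*}
\| Z \|_F^\theta \leq C \E \| Z g' \|^\theta \leq C \E |\langle g, Z g' \rangle|^\theta.
\end{equation*}
Apply this with $Z = X^T Q Y$ and average over $Q$ first. We obtain
\begin{equation*}
\E \| X^T Q Y \|_F^\theta \leq C \E (\kappa \| X g \| \| Y g' \|)^\theta \leq C (\kappa \| X \|_F \| Y \|_F)^\theta.
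\end{equation*}

Boole's identity \cite[Chapter 8]{AWbook} states that, for a unit vector $\phi$ and $\tau > 0$, the set $\{ v \in \R : |\langle \phi, (v + S)^{-1} \phi \rangle| > \tau \}$ has measure $2/\tau$. The quadratic form bound for $Q = (v+S)^{-1}$ follows, and with it \eqref{e.scalar}.

Next, let $\phi$ be real, let $\eta > 0$, and put $F(V) = \langle \phi, (H_\Lambda - E - i \eta)^{-1} \phi \rangle$. This function is bounded and holomorphic, with $\Im F \geq 0$, when every $V_t$ lies in the closed lower half-plane. For $\tau \geq 0$, the Poisson formula in each variable gives
\begin{equation*}
\E e^{i \tau F(V)} = e^{i \tau F(-i\gamma, ..., -i\gamma)}.
\end{equation*}
Send $\eta \to 0$. It follows that $\langle \phi, G_\Lambda \phi \rangle$ has the Cauchy law with location $\operatorname{Re} z$ and scale $\Im z$, where
\begin{equation*}
z = \langle \phi, (H^0_\Lambda - E - i N \gamma)^{-1} \phi \rangle
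\end{equation*}
and $H^0_\Lambda$ is the operator with $V = 0$. Hence $\E |\langle \phi, G_\Lambda \phi \rangle|^\theta \leq C |z|^\theta$. Since $|z| \leq \gamma^{-1} \| \phi \|^2$, we obtain \eqref{e.apriori}.

For \eqref{e.ends}, take $\phi = \delta_1 \pm \delta_n$ and polarize. It suffices to bound the corner entries of $G^0 = (H^0_{[1,n]} - E - i \gamma)^{-1}$. Write $E + i \gamma = \zeta + \zeta^{-1}$ with $|\zeta| < 1$. Then
\begin{equation*}
G^0(1,1) = G^0(n,n) = - \frac{\zeta (1 - \zeta^{2n})}{1 - \zeta^{2n+2}} \quad \mbox{and} \quad G^0(1,n) = - \frac{\zeta^n (1 - \zeta^2)}{1 - \zeta^{2n+2}}.
\end{equation*}
From $|\zeta|^{-1} - |\zeta| \geq \gamma$ we get $|\zeta|^2 \leq 1 - \gamma/2$. Thus $|\zeta|^{2n+2} \leq e^{-1}$, and all the corner entries have modulus at most $4$.

For \eqref{e.spectral}, let $\Im z > 0$ and let $H'$ be $H_\Lambda$ with $V_b$ set to zero. The Poisson formula gives
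\begin{equation*}
\E_b \langle \delta_x, (H_\Lambda - z)^{-1} \delta_x \rangle = \psi(x), \quad \mbox{where } \psi = (H' - i \gamma n_b - z)^{-1} \delta_x.
\end{equation*}
Since $\Im \psi(x) \geq \gamma \langle \psi, n_b \psi \rangle \geq \gamma |\psi(x)|^2$, we have $|\psi(x)| \leq \gamma^{-1}$. By Stieltjes inversion, the averaged spectral measure of $\delta_x$ has density at most $(\pi \gamma)^{-1}$.
\end{proof}

For the rest of the paper, let $s = 1/4$. The Cauchy--Schwarz inequality and \eqref{e.apriori} allow us to double this exponent:
\begin{equation}
\label{e.double}
\E |G_\Lambda(x,y)|^{2s} \leq \gamma^{-C} (\E |G_\Lambda(x,y)|^s)^{1/2}.
\end{equation}
The two \emph{faces} of a finite interval $J$ are
\begin{equation*}
\partial^+ J = \{ y \in J^N : \max y = \max J \} \quad \mbox{and} \quad \partial^- J = \{ y \in J^N : \min y = \min J \}.
\end{equation*}
We now average over the potential at a single site.

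\begin{lemma}
\label{l.cut}
Suppose the site $b$ splits $J$ into nonempty intervals $J_1$ on its left and $J_2$ on its right. Let $x \in J_1^N$ and $A \subseteq J_2^N$. If $V_b$ is sampled independently of the other sites from any law with density at most $\kappa$, then
\begin{equation*}
\E_b \| G_J(x,A) \|_F^s \leq C \kappa^s \| G_{J_1}(x,\partial^+ J_1) \|_F^s \, \| G_{J_2}(\partial^- J_2, A) \|_F^s
\end{equation*}
almost surely.
\end{lemma}

\begin{proof}
Let $\Gamma = \{ z \in J^N : n_b(z) \geq 1 \}$ and $\Omega = J^N \setminus \Gamma$. Let $T$ be the block of $H_J$ with rows $\Gamma$ and columns $\Omega$. The operator $H_\Omega$ does not involve $V_b$. The Schur complement formula gives
\begin{equation*}
G_J(\Omega,\Omega) = G_\Omega + G_\Omega T^T (V_b n_b + S)^{-1} T G_\Omega,
\end{equation*}
where $S$ is a real symmetric matrix on $\ell^2(\Gamma)$ that does not depend on $V_b$.

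A configuration can leave $J_1^N$ or $J_2^N$ only by entering $\Gamma$. Therefore $H_{J_1}$ and $H_{J_2}$ are direct summands of $H_\Omega$, and $G_\Omega(x,A) = 0$. Since $n_b \geq 1$ on $\Gamma$, we can write
\begin{equation*}
G_J(x,A) = X^T (V_b + n_b^{-1/2} S n_b^{-1/2})^{-1} Y,
\end{equation*}
where $X = n_b^{-1/2} T G_\Omega(\Omega,x)$ and $Y = n_b^{-1/2} T G_\Omega(\Omega,A)$. We have $\| T \| \leq 2N$, and the only points of $J_1^N \cup J_2^N$ adjacent to $\Gamma$ are those in $\partial^+ J_1 \cup \partial^- J_2$. Thus
\begin{equation*}
\| X \|_F \leq 2N \| G_{J_1}(x,\partial^+ J_1) \|_F \quad \mbox{and} \quad \| Y \|_F \leq 2N \| G_{J_2}(\partial^- J_2, A) \|_F.
\end{equation*}
The lemma now follows from \eqref{e.scalar}.
\end{proof}

\section{Exponential decay}

We argue by induction on $N$. When $N \geq 2$, we assume throughout this section that, for every smaller number of particles, every energy is localized at a common length $\ell'$ satisfying
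\begin{equation*}
\gamma^{-1} \leq \ell' \leq \gamma^{-C}.
\end{equation*}
Since $\gamma \leq 1/2$, the factor $\gamma^{-C}$ absorbs constants. It also absorbs powers: we have $d^{C} e^{-c d/\ell'} \leq \gamma^{-C} e^{-c d/\ell'}$ for $d \geq 0$, after adjusting the constants on the right.

We first show that configurations of large diameter are controlled by the induction hypothesis.

\begin{lemma}
\label{l.separated}
If $N \geq 2$, $E \in \R$, and $x, y \in J^N$, then
\begin{equation*}
\E |G_J(x,y)|^s \leq \gamma^{-C} e^{- c m / \ell'}, \quad \mbox{where } m = \min \{ D(x,y), \diam y \}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{e.apriori}, we may assume $\rho = \lfloor m / 4N \rfloor > r$. Split the particles of $y$ into clusters by cutting at every gap larger than $3 \rho$ between consecutive positions. Each cluster has diameter at most $3(N-1) \rho < \diam y$, so there are at least two clusters. For a cluster $y_\alpha$, let
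\begin{equation*}
J_\alpha = J \cap [\min y_\alpha - \rho, \max y_\alpha + \rho].
\end{equation*}
These intervals have at most $3 N \rho$ sites each, and their mutual distances exceed $r$.

Let $\Lambda$ be the set of configurations in which each particle lies in the interval of its own cluster. Then $H_\Lambda$ is a tensor sum of independent operators $H_{J_\alpha}$, each with fewer than $N$ particles. Every $z \in \Lambda$ satisfies $D(z,y) \leq 3 N \rho < m$, so $x \notin \Lambda$. The resolvent identity gives
\begin{equation}
\label{e.geometric}
G_J(x,y) = - \sum G_J(x,z') G_\Lambda(z,y),
\end{equation}
where the sum is over adjacent pairs $z \in \Lambda$ and $z' \in J^N \setminus \Lambda$.

For each such $z$, some cluster satisfies $D(z_\alpha, y_\alpha) \geq \rho$. Diagonalize the tensor sum of the other clusters, with eigenvalues $e_k$. This expresses $G_\Lambda(z,y)$ as a sum of at most $|\Lambda|$ terms $a_k G_{J_\alpha}(z_\alpha, y_\alpha; E - e_k)$. Here $|a_k| \leq 1$, and $(a_k,e_k)$ is independent of the potential in $J_\alpha$. The induction hypothesis gives
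\begin{equation*}
\E |G_\Lambda(z,y)|^s \leq |\Lambda| \gamma^{-C} e^{-\rho/\ell'}.
\end{equation*}
By the Cauchy--Schwarz inequality, \eqref{e.apriori}, and \eqref{e.double}, each term of \eqref{e.geometric} has $s$th moment at most $\gamma^{-C} |\Lambda|^{1/4} e^{-\rho/4\ell'}$. There are at most $2N|\Lambda|$ terms, and $|\Lambda| \leq (3N\rho)^N$. Summing proves the lemma.
\end{proof}

We now fix the diameter beyond which we apply Lemma \ref{l.separated}. Let
\begin{equation*}
w = \begin{cases} \lceil \gamma^{-1} \rceil & \mbox{if } N = 1, \\ \lceil C_1 \ell' \log(1/\gamma) \rceil & \mbox{if } N \geq 2, \end{cases}
\end{equation*}
where the large constant $C_1$ is chosen in the proof of Lemma \ref{l.face}. Let $\partial^\pm_w J$ be the set of $y \in \partial^\pm J$ with $\diam y \leq w$. Each of these two sets has at most
\begin{equation*}
p = N (w+1)^{N-1}
\end{equation*}
elements. When $N = 1$, we have $\partial^\pm_w J = \partial^\pm J$, and all terms below that involve a diameter larger than $w$ are absent. For $I = [1,n]$, define
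\begin{equation*}
f_n(E) = \big( \E \| G_I(\partial^-_w I, \partial^+_w I; E) \|_F^{2s} \big)^{1/2}.
\end{equation*}

Fix a barrier height $M \geq \gamma w \geq 1$. The probability $q$ that $M \leq V_b \leq 2M$ satisfies
\begin{equation}
\label{e.q}
\frac{\gamma}{5 \pi M} \leq q \leq \frac{\gamma}{\pi M} \leq \frac{1}{\pi w}.
\end{equation}
Conditioned on this event, $V_b$ has density at most $5/M$. Our criterion for decay involves an average of $f_n$ over the distance to the next barrier:
\begin{equation*}
\Theta_M(E) = \sum_{j \geq 0} q e^{-qj/4} (1 + f_{2w+1+j}(E)).
\end{equation*}

\begin{lemma}
\label{l.face}
There is a constant $c_0 > 0$ with the following property. If $\Theta_M(E) \leq c_0 M^s$, $J = [a,t-1]$, and $x \in J^N$, then
\begin{equation*}
\E \| G_J(x,\partial^+ J) \|_F^s \leq \gamma^{-C} (1 + \diam x)^N e^{-q (t - \max x)/4}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $a$ and $x$, and denote the left side by $\Phi(t)$ for $t > \max x$. Let $R = t - \max x$ and $\Delta = \diam x$. We have
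\begin{equation*}
\| G_J(x,\partial^+ J) \|_F^s \leq \| G_J(x,\partial^+_w J) \|_F^s + \sum_{\substack{y \in \partial^+ J \\ \diam y > w}} |G_J(x,y)|^s.
\end{equation*}
At most $(d+1)^N$ configurations in a face have diameter at most $d$. We estimate the right side in three parts.

\emph{Diameters $d > \max\{ w, R/4 \}$.} Here $D(x,y) \geq R - 1$, so $\min \{ D(x,y), d \} \geq (R-1)/4$. If $d \geq 2(\Delta + R)$, then also
\begin{equation*}
D(x,y) \geq \min x - \min y = d - \Delta - R + 1 \geq d/2.
\end{equation*}
Apply Lemma \ref{l.separated}, using the first bound when $d < 2(\Delta+R)$ and the second otherwise. The total contribution to $\Phi(t)$ is at most
\begin{equation}
\label{e.source1}
\gamma^{-C} (1 + \Delta)^N e^{-c R/\ell'}.
\end{equation}

\emph{Diameters $w < d \leq R/4$.} We may assume $w \geq 4$. The site $b = t - 2d$ then lies strictly between $\max x$ and $\min y$. Let $J_2 = [b+1,t-1]$. Lemma \ref{l.cut} with $\kappa = \gamma^{-1}$, together with the independence of the two sides of $b$, gives
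\begin{equation*}
\E |G_J(x,y)|^s \leq C \gamma^{-s} \Phi(b) \sum_{z \in \partial^- J_2} \E |G_{J_2}(z,y)|^s.
\end{equation*}
The sum has at most $(2d)^N$ terms, and each has $D(z,y) \geq d - 2 \geq d/2$. By Lemma \ref{l.separated}, the total contribution to $\Phi(t)$ is at most
\begin{equation}
\label{e.far}
\sum_{w < d \leq R/4} \gamma^{-C} e^{-c d/\ell'} \Phi(t - 2d).
\end{equation}

\emph{Diameters at most $w$.} We look for the rightmost barrier $b$ with
\begin{equation*}
\max x < b \leq t - 2w - 2.
\end{equation*}
By \eqref{e.q}, the probability that there is none is at most $C e^{-qR}$. By the Cauchy--Schwarz inequality and \eqref{e.apriori}, this event contributes at most
\begin{equation}
\label{e.source2}
\gamma^{-C} e^{-qR/2}.
\end{equation}

Now consider the event that the rightmost barrier is $b = t - 2w - 2 - j$. Let $J_2 = [b+1,t-1]$, which has $n = 2w+1+j$ sites and satisfies $\partial^+_w J_2 = \partial^+_w J$. The event says that $b$ is a barrier and that the first $j$ sites of $J_2$ are not. It imposes no condition to the left of $b$. Apply Lemma \ref{l.cut} with $\kappa = 5/M$, then independence, and then the Cauchy--Schwarz inequality on $J_2$. The contribution of the event is at most
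\begin{equation*}
C q M^{-s} \Phi(b) (1-q)^{j/2} \big( \E \| G_{J_2}(\partial^- J_2, \partial^+_w J_2) \|_F^{2s} \big)^{1/2}.
\end{equation*}

Suppose $z \in \partial^- J_2$ has diameter $d > w$ and $y \in \partial^+_w J_2$. Since $n \geq 2w+1$, we have
\begin{equation*}
D(z,y) \geq n - w - 1 \geq (n-1)/2 \geq d/2.
\end{equation*}
Lemma \ref{l.separated}, the symmetry of $G_{J_2}$, and \eqref{e.double} give
\begin{equation*}
\E \| G_{J_2}(\partial^- J_2, \partial^+_w J_2) \|_F^{2s} \leq f_n^2 + \sum_{d > w} (d+1)^{2N} \gamma^{-C} e^{-cd/\ell'} \leq f_n^2 + 1,
\end{equation*}
provided $C_1$ is large. The total contribution of the events with a barrier is therefore at most
\begin{equation}
\label{e.near}
C M^{-s} \sum_{0 \leq j < R - 2w - 2} q e^{-qj/2} (1 + f_{2w+1+j}) \Phi(t - 2w - 2 - j).
\end{equation}

We have shown that $\Phi(t)$ is at most the sum of \eqref{e.source1}, \eqref{e.far}, \eqref{e.source2}, and \eqref{e.near}. The constants in \eqref{e.source1} and \eqref{e.far} do not depend on $C_1$, and $q \leq 1/w$. We can therefore choose $C_1$ so large that, with these constants, $q \leq c/\ell'$ and
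\begin{equation*}
\sum_{d > w} \gamma^{-C} e^{-cd/\ell' + qd/2} \leq \tfrac14.
\end{equation*}
The sum of \eqref{e.source1} and \eqref{e.source2} is then at most $\frac12 A e^{-qR/4}$, where $A = \gamma^{-C} (1 + \Delta)^N$.

Suppose $\Phi(t') \leq A e^{-q (t' - \max x)/4}$ for all $\max x < t' < t$. Then \eqref{e.far} is at most $\frac14 A e^{-qR/4}$. Since $q(2w+2) \leq 4$, the sum \eqref{e.near} is at most
\begin{equation*}
C M^{-s} \Theta_M(E) A e^{-qR/4} \leq \tfrac14 A e^{-qR/4},
\end{equation*}
provided $c_0$ is small. Thus $\Phi(t) \leq A e^{-qR/4}$, and the lemma follows by induction on $t$.
\end{proof}

One more cut turns the bound on a face into a bound between arbitrary configurations.

\begin{lemma}
\label{l.criterion}
If $\Theta_M(E) \leq c_0 M^s$, then
\begin{equation*}
\E |G_J(x,y)|^s \leq (M/\gamma)^C e^{- q D(x,y)/8}
\end{equation*}
for all finite intervals $J$ and all $x, y \in J^N$. In particular, if $M \leq \gamma^{-C}$, then $E$ is localized at length $C M/\gamma$.
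\end{lemma}

\begin{proof}
Let $D = D(x,y)$. By \eqref{e.apriori}, we may assume $D \geq 3$. If $x$ or $y$ has diameter at least $D/4$, then the bound follows from Lemma \ref{l.separated}, since $q \leq c/\ell'$ for large $C_1$.

Otherwise, after possibly exchanging $x$ and $y$, we have $\min y - \max x \geq 3D/4$. Apply Lemma \ref{l.cut} at $b = \min y - 1$ with $\kappa = \gamma^{-1}$. The two factors are independent. Lemma \ref{l.face} bounds the first. Its mirror image, which holds because $u$ is even, bounds the second. We obtain
\begin{equation*}
\E |G_J(x,y)|^s \leq \gamma^{-C} (1 + D)^{2N} e^{-3qD/16} \leq \gamma^{-C} q^{-2N} e^{-qD/8}.
\end{equation*}
Both claims now follow from \eqref{e.q}.
\end{proof}

It remains to verify the criterion. In each case we use $\sum_{j \geq 0} q e^{-qj/4} \leq C$.

\begin{proof}[Proof of Theorem \ref{t.many}]
When $N = 1$, we have $2w + 1 \geq 2/\gamma$. By \eqref{e.ends}, we get $\Theta_M(E) \leq C$ for all $M$ and $E$. Taking $M$ to be a large constant, Lemma \ref{l.criterion} shows that every energy is localized at length $C/\gamma$.

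When $N \geq 2$, apply \eqref{e.apriori} with $X$ and $Y$ the coordinate inclusions of $\partial^-_w I$ and $\partial^+_w I$. This gives $f_n(E) \leq C (p/\gamma)^s$, and hence $\Theta_M(E) \leq C (p/\gamma)^s$. Taking $M = C p/\gamma$, we conclude that every energy is localized at length
\begin{equation}
\label{e.recursion}
C p \gamma^{-2} \leq C \gamma^{-2} (\ell' \log(1/\gamma))^{N-1}.
\end{equation}
This is at most $\gamma^{-C}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.two}]
By the one-particle case, we can take $\ell' = C/\gamma$. Then $p \leq C \gamma^{-1} \log(1/\gamma)$, and \eqref{e.recursion} gives the case $K = \gamma^{-1}$.

For general $K$, let $B \subset \R$ be a Borel set of measure $1/K$. Fix the potential and apply \eqref{e.scalar} with $S = H_I$ and with $-v$ uniform on $B$. Averaging over the potential and using Jensen's inequality, we obtain
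\begin{equation*}
K \int_B f_n(E) \,dE \leq \Big( K \int_B f_n(E)^2 \,dE \Big)^{1/2} \leq C (K p)^s.
\end{equation*}
It follows that
\begin{equation*}
K \int_B \Theta_M(E) \,dE \leq C (K p)^s,
\end{equation*}
with a constant that does not depend on $M$ or $B$. Take $M = C_2 K p$, with $C_2$ so large that the right side is less than $c_0 M^s$. Then $\{ E : \Theta_M(E) > c_0 M^s \}$ contains no set of measure $1/K$, so its measure is at most $1/K$. By Lemma \ref{l.criterion}, every other energy is localized at length $C K p/\gamma$.
\end{proof}

We pass to eigenfunctions by a variant of the interpolation argument of Aizenman \cite{Ai}.

\begin{proof}[Proof of Corollary \ref{c.dynamics}]
Let $D = D(x,y)$. If $D = 0$, the claim follows from the Cauchy--Schwarz inequality and \eqref{e.spectral}. Otherwise, after reflecting and exchanging $x$ and $y$ if necessary, we have $b := \max x = \max y + D$.

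Let $J_1 = J \cap (-\infty,b)$ and $g_z(E) = G_{J_1}(y,z;E)$. These functions do not depend on $V_b$. By \eqref{e.spectral}, almost surely $\psi_k(x) = 0$ whenever $E_k$ is an eigenvalue of $H_{J_1}$, so we may discard such $k$. For the others, the eigenvalue equation on $J_1^N$ gives
\begin{equation*}
\psi_k(y) = - \sum_{z,z'} g_z(E_k) \psi_k(z'),
\end{equation*}
where the sum is over adjacent pairs $z \in \partial^+ J_1$ and $z' \in J^N \setminus J_1^N$. Therefore
\begin{align*}
|\psi_k(y)| & \leq \sum_{z,z'} \min \{ |g_z(E_k) \psi_k(z')|, |\psi_k(y)| \} \\
& \leq \sum_{z,z'} |g_z(E_k)|^{s/2} |\psi_k(z')|^{s/2} |\psi_k(y)|^{1-s/2}.
\end{align*}
H\"older's inequality gives $\sum_k |\psi_k(z')|^s |\psi_k(y)|^{2-s} \leq 1$. Using the Cauchy--Schwarz inequality, then \eqref{e.spectral}, and then \eqref{e.localized}, we find
\begin{align*}
\E \sum_{E_k \in B} |\psi_k(x) \psi_k(y)|
& \leq N \sum_{z \in \partial^+ J_1} \Big( \E \sum_{E_k \in B} |\psi_k(x)|^2 |g_z(E_k)|^s \Big)^{1/2} \\
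& \leq \gamma^{-C} |B|^{1/2} \sum_{z \in \partial^+ J_1} e^{-D(y,z)/2\ell}.
\end{align*}
If $|\min z - \min y| = j$, then $D(y,z) \geq \max \{ D - 1, j \}$, and there are at most $2 (j + D + \diam y)^N$ such $z$. Since $\ell \leq \gamma^{-C}$, the last sum is at most $\gamma^{-C} (1 + \diam y)^N e^{-D/8\ell}$.
\end{proof}

\end{document}
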